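# Universal dynamics is open and dense among Beltrami flows on $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A volume preserving flow is universal if its rescaled Poincaré maps approximate every area preserving embedding of the disk. Berger, Florio and Peralta-Salas proved that, among Beltrami fields on $\mathbb R^3$ with sharp decay, universality is topologically generic in a certain non-empty open set, the Newhouse domain. We show that this domain is the whole space, and that universality holds on an open and dense subset of it. As consequences, a Gaussian random Beltrami field is almost surely universal, and the flat torus and the round sphere carry universal steady Euler flows. Density comes from an optical construction performed far from the origin. Openness comes from a class of perturbed standard maps which reproduces itself under renormalization.

## 1. Introduction and statements of the main results

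A steady Euler flow is a vector field $X$ such that $\nabla_XX=-\nabla P$ and $\operatorname{div}X=0$ for some pressure $P$. Arnold [Ar] showed that analytic steady flows are essentially integrable unless the velocity is collinear with the vorticity. For the solutions of $\operatorname{curl}X=\lambda X$, with $\lambda\ne0$ constant, he expected stream lines as intricate as the orbits of celestial mechanics.

On $\mathbb R^3$ we normalize $\lambda=1$ and call such solutions *Beltrami fields*. Let $\mathscr B$ be the Banach space of Beltrami fields with sharp decay:
$$\|X\|:=\sup_{x\in\mathbb R^3}(1+|x|)\,|X(x)|<\infty .$$
By interior estimates for $\Delta X+X=0$, this norm controls the same weighted norm of every derivative. So $\mathscr B$ and its topology are those of Berger, Florio and Peralta-Salas [BFP].

Let $\mathbb D$ be the closed unit disk and $\mathbb I=[-1,1]$. Let $\mathrm{Symp}$ be the space of smooth embeddings $\mathbb D\to\mathbb R^2$ preserving area and orientation, with the $C^\infty$ topology.

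**Definition 1.1** ([BFP]). A *renormalized iteration* of $X$ is an element of $\mathrm{Symp}$ of the form $\phi^{-1}\circ F\circ\phi|_{\mathbb D}$, where $\phi$ is an embedding of $\mathbb R^2$ transverse to $X$ and $F$ is the first return map to $\phi(\mathbb R^2)$. The field is *universal* if its renormalized iterations are dense in $\mathrm{Symp}$. It is *compactly universal* if its restriction to some bounded open set is universal.

A set $\mathscr E\subset\mathscr B$ is *para-universal* if the following holds for every $J\ge0$, every non-empty open $\mathcal V\subset\mathscr E$ and every non-empty open set $\mathcal O$ of smooth families $\mathbb I^J\to\mathrm{Symp}$: some smooth family in $\mathcal V$ has a family of renormalized iterations in $\mathcal O$.

The *Newhouse domain* $\mathcal N$ is the interior of the closure of the set of fields having a homoclinic tangency which unfolds non-degenerately in $\mathscr B$. The main results of [BFP] are that $\mathcal N$ is non-empty and para-universal, and that a topologically generic field of $\mathcal N$ is compactly universal. We remove the restriction to $\mathcal N$, and we replace genericity by openness and density.

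**Theorem A.** *There is an open and dense subset of $\mathscr B$ all of whose elements are compactly universal.*

An exceptional set is unavoidable: a non-zero axisymmetric field of $\mathscr B$ has a non-constant analytic first integral, so it is not universal. The density in Theorem A rests on our second result.

**Theorem B.** *The whole space $\mathscr B$ is para-universal, and $\mathcal N=\mathscr B$.*

Openness allows us to pass from category to probability, and to closed manifolds, where the eigenspaces of curl have finite dimension. The Gaussian ensembles below are those of Enciso, Peralta-Salas and Romaniega [EPR].

**Theorem C.**

1. *The Gaussian random Beltrami field on $\mathbb R^3$ is almost surely compactly universal.*
2. *Let $L\to\infty$ through integers congruent to $1,2,3,5$ or $6$ modulo $8$. With probability tending to $1$, the Gaussian random eigenfield of curl on $\mathbb R^3/2\pi\mathbb Z^3$ with eigenvalue $\sqrt L$ is universal, together with a neighborhood of it in its eigenspace.*
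3. *For every large integer $\lambda$, the $\lambda$-eigenspace of curl on the round sphere $\mathbb S^3$ contains a non-empty open set of universal fields.*

## 2. Contributions to the state of the art

Beltrami fields with sharp decay can have knotted invariant tori [EP], and random Beltrami fields have invariant tori and horseshoes almost surely [EPR]. To our knowledge, [BFP] is the strongest earlier result on universality for these fields. On the torus and the sphere it gives, through the inverse localization of [EPT], each phenomenon of finite codimension, at an eigenvalue which depends on the phenomenon. In Theorem C a single eigenfield is universal.

For surface maps, universality was introduced by Turaev [Tu]. It is generic in Newhouse domains [GST] and near elliptic points [GT]; see [MT] for higher dimensions. These proofs use unfoldings with unboundedly many parameters. For this reason the application to celestial mechanics in [GM] needs unboundedly many bodies. We need a robust statement instead (Theorem D below). As we know of no published proof, we give a complete one.

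Several ideas are borrowed:

- Rescaling near tangencies, and creating tangencies by varying a ratio of multipliers, come from [GST].
- The anti-integrable limit is due to Aubry and Abramovici [AA].
- The approximation of a separatrix map by standard maps goes back to Chirikov [Ch].
- The study of the splitting at a complex singularity is Lazutkin's method; see [Ge].
- An analogy between force-free fields and light rays is classical; see [CG].

Besides standard facts, we quote Moser's normal form (Theorem 4.3) and the non-vanishing of Lazutkin's constant (Theorem 6.2). Theorem C also uses basic properties of the ensembles of [EPR].

**Remark 2.1.** In Theorem B the region containing the orbits must depend on $\mathcal V$, because a field close to a plane wave on a given ball has no closed orbit there. So the bounded set in the para-universality theorem of [BFP] is to be understood locally in $\mathcal N$.

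## 3. Structure of the proof

### 3.1. Return maps

Let $X$ preserve a volume form on a ball of $\mathbb R^3$. Its *flux form* $\iota_X\mathrm{vol}$ is closed, hence exact. A *section* is a transverse embedding $\phi$ of an open subset $\Sigma$ of the plane, or of the cylinder $\mathbb R/2\pi\mathbb Z\times\mathbb R$, which pulls the flux form back to a constant multiple of $dx\wedge dy$. If the first return time to $\phi(\Sigma)$ is smooth on $\phi(V)$, where $V\subset\Sigma$, we call the induced map $f:V\to\Sigma$ a *return map*.

Return maps preserve area. On the cylinder, a return map homotopic to the inclusion has *zero flux*, that is, it preserves $\oint y\,dx$. This is Stokes' formula on the tube of orbits joining a loop to its image. If $\Sigma$ is a round disk and $V\supset\mathbb D$, then $f|_{\mathbb D}$ is a renormalized iteration: reparametrize $\Sigma$ by $\mathbb R^2$ without moving $\mathbb D\cup f(\mathbb D)$.

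**Lemma 3.1.** *After shrinking $V$ and $\Sigma$ slightly, a return map on a disk persists under $C^\infty$-small perturbations of the flux form. It depends continuously on that form, and smoothly on parameters. If the section is analytic, the same holds for holomorphic extensions, on fixed complex neighborhoods of the orbits and of $V$, with holomorphic dependence on parameters.*

*Proof.* The flux form determines the orbits, so the Poincaré map to the same disk persists. The new flux form pulls back to a constant times $\rho\,dx\wedge dy$, with $\rho$ close to $1$. Use the coordinates $(\int_0^x\rho(s,y)\,ds,\ y)$. ∎

### 3.2. Structure of the proof of Theorem B: perturbations at infinity

Consider the plane wave $\Pi(x)=(\cos x_3,-\sin x_3,0)$, which is a Beltrami field. The next two statements are proved in Section 5.

**Proposition 3.2.** *Let $X\in\mathscr B$. After a rotation of $\mathbb R^3$, there are $a\ge0$ and points $z_n\to\infty$ such that $|z_n|\,X(z_n+\cdot)\to a\Pi$ in $C^\infty_{loc}$.*

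**Proposition 3.3.** *Let $a\ge0$, $\epsilon>0$, and let $\mathcal O$ be a non-empty open set of families $\mathbb I^J\to\mathrm{Symp}$. There is a smooth family $(Y_p)$ in $\mathscr B$ with $\sup|Y_p|<\epsilon$ such that the fields $a\Pi+Y_p$ have return maps, on analytic disk sections, whose restrictions to $\mathbb D$ form a family in $\mathcal O$.*

*Proof of Theorem B.* Given $X$, $\epsilon$ and $\mathcal O$, apply both propositions and put
$$X_{n,p}=X+|z_n|^{-1}Y_p(\cdot-z_n).$$
Since $1+|x|\le|z_n|+1+|x-z_n|$, for large $n$ and all $p$ we have
$$\|X_{n,p}-X\|\le\sup|Y_p|+\|Y_p\|/|z_n|<\epsilon .$$
Moreover $|z_n|X_{n,p}(z_n+\cdot)\to a\Pi+Y_p$. By Lemma 3.1, the family $(X_{n,p})_p$ has renormalized iterations in $\mathcal O$ for large $n$, again on analytic sections. So $\mathscr B$ is para-universal.

The one-parameter families which unfold a quadratic homoclinic tangency non-degenerately, at some interior parameter, have non-empty interior. Taking this interior as $\mathcal O$ gives $\mathcal N=\mathscr B$. ∎

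### 3.3. Structure of the proofs of Theorems A and C: robust universality

From now on, the holomorphic maps that we iterate are real and area preserving. They are defined on open subsets of $\mathbb C^2$ or of $\mathbb C/2\pi\mathbb Z\times\mathbb C$. Let $\Delta_R$ be the closed ball of radius $R$ in $\mathbb C^2$.

**Definition 3.4.** A set $\mathcal F$ of holomorphic maps *generates* an entire map $G$ if, whenever $\Delta_R\cup G(\Delta_R)\subset\operatorname{int}\Delta_{R'}$, the map $G$ is a uniform limit on $\Delta_R$ of maps $\phi^{-1}f^N\phi$, where:

- $f\in\mathcal F$, and $\phi$ is a real holomorphic embedding of $\Delta_{R'}$ in the domain of $f$, with constant Jacobian;
- $f^j(\phi(\Delta_R))$ is disjoint from $\phi(\Delta_{R'})$ for $0<j<N$.

If $f$ extends a return map of $X$, then so does $\phi^{-1}f^N\phi$, by the second condition. The set of generated maps is closed under locally uniform limits and under real affine conjugacies.

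Generation is also *transitive*. Indeed, an approximation $G\approx\phi^{-1}g^M\phi$ involves only a compact part of $\mathbb C^2$. So it persists, together with the disjointness, when $g$ is replaced by a close map $\phi_1^{-1}f^N\phi_1$. One then uses $\phi_1\circ\phi$ and $MN$.

Near a quadratic tangency of two curves, write them as graphs. The critical value of their difference, as a function of the parameter, is the *splitting function* of the tangency.

**Definition 3.5.** Let $m\ge2$. An $m$-parameter family $(f_p)$ of area preserving maps is *critical* at $p_0$ if:

- $f_{p_0}$ has homoclinically related saddle orbits $O_1,O_2$, with unstable multipliers $\lambda_1<-1$ and $\lambda_2$;
- $W^u(O_2)$ and $W^s(O_1)$ have $m-1$ distinct orbits of quadratic tangency, with splitting functions $\mu_j$;
- with $\theta=\log|\lambda_1|/\log|\lambda_2|$, the map $(\mu_1,\dots,\mu_{m-1},\theta)$ is a local diffeomorphism at $p_0$.

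Criticality depends only on the $1$-jet of the family with respect to $p$ at $p_0$. Being critical at some interior parameter is an open condition.

Let $\mathcal P$ be the group generated by the real affine symplectic maps and the Hénon maps $H_g(x,y)=(g(x)-y,\,x)$, with $g$ a real polynomial. We also put
$$F_{a,b}=S_a^-S_b^-S_b^+S_a^+,\qquad S_a^\pm(u,e)=(u+e',e'),\quad e'=e\pm(a-u^2/2).$$
The following is proved in Section 4.

**Proposition 3.6.** *(a) The family $(F_{a,b})$ is critical at some parameter with $a>b$.*

*(b) A holomorphic critical two-parameter family, restricted to any real neighborhood of the critical parameter, generates every element of $\mathcal P$.*

To replace the two parameters by a single map, we use the following class.

**Definition 3.7.** Let $\mathcal D_h=\{|y|\le1,\ h^2e^{|\operatorname{Im}x|}\le1\}\subset\mathbb C/2\pi\mathbb Z\times\mathbb C$. A return map from $\{|y|\le1\}$ to the annulus $\{|y|<3\}$ is *$h$-standard* if it extends holomorphically to $\mathcal D_h$ and lies there at distance less than $h^{20}$ from a map
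$$(x,y)\mapsto(x+\omega(y'),\,y'),\qquad y'=y+h^2\sin x .$$
Here $\omega$ is real and holomorphic on $|y|\le3$, with $\omega(0)=0$ and $|\omega'(y)-1|\le h|y|$. The case $\omega(y)=y$ is the standard map $\mathrm{St}_h$.

**Proposition 3.8.** *There is $h_0>0$ with the following property. If $X$ has an $h$-standard return map with $h\le h_0$, then $X$ has a sequence of return maps whose holomorphic extensions generate $F_{a,b}$ for all $a>b$.*

This is proved in Section 6. Together these propositions give the robust statement.

**Theorem D.** *Let $X_p=X_0+p_1Z_1+p_2Z_2$ be Beltrami fields whose return maps on an analytic disk section form a family which is critical at $0$. Then for arbitrarily small $p$ there are $R,\epsilon>0$ with the following property. Every volume preserving field on the ball of radius $R$ is universal, provided that its flux form extends holomorphically to the complex ball of radius $R$ and is $\epsilon$-close there to that of $X_p$.*

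*Proof.* Let $\psi(x,y)=\sqrt{2(y+4)}\,(\cos x,\sin x)$, a chart with constant Jacobian. By Lemma 4.1(b) below, there is $G\in\mathcal P$ such that $\psi^{-1}G\psi$ is $\frac12h_0^{20}$-close to $\mathrm{St}_{h_0}$ on $\mathcal D_{h_0}$.

The return maps $f_p$ form a holomorphic family by Lemma 3.1. By Proposition 3.6(b), there are arbitrarily small $p$, and $\phi$, $N$, such that $\psi^{-1}\phi^{-1}f_p^N\phi\,\psi$ is an $h_0$-standard return map. By Lemma 3.1 this remains true, with the same $\phi$ and $N$, for every field as in the statement.

For such a field, Proposition 3.8, Proposition 3.6 and transitivity show that its return maps generate all of $\mathcal P$. By Lemma 4.1(a), it is universal. ∎

*Proof of Theorem A.* Give the space of all Beltrami fields on $\mathbb R^3$ the compact-open topology. Convergence in this topology implies convergence on compact subsets of $\mathbb C^3$, by the Poisson formula for the harmonic functions $X(x)e^{x_4}$ on $\mathbb R^4$. Let $\mathcal U_R$ be the interior of the set of fields which are universal in the ball of radius $R$, and let $\mathcal U=\bigcup_R\mathcal U_R$. Then $\mathcal U\cap\mathscr B$ is open in $\mathscr B$.

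Let $\mathcal V\subset\mathscr B$ be open and non-empty. By Proposition 3.6(a) and a rescaling, there is a non-empty open set of two-parameter families in $\mathrm{Symp}$ which are critical at some parameter. The proof of Theorem B realizes one of them by a family in $\mathcal V$, on analytic sections. Replace that family by its linearization at the critical parameter. Theorem D then gives a point of $\mathcal U\cap\mathcal V$. ∎

*Proof of Theorem C.* We use three facts from [EPR, §3 and §7]. The law of the Gaussian field on $\mathbb R^3$ is invariant and ergodic under translations. Its support is the set of all Beltrami fields. The random fields on the torus, rescaled by $\sqrt L$, converge to it in law on every ball.

The set $\mathcal U$ is open, non-empty and translation invariant, so it has probability one. This is (1). It follows that the probability of $\mathcal U_R$ tends to $1$ as $R\to\infty$. Each $\mathcal U_R$ is open, and the ball of radius $R$ embeds in the rescaled torus for large $L$. The portmanteau theorem gives (2).

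For (3), consider $\alpha=z_1^{\lambda-2}(z_1dz_2-z_2dz_1)$ on $\mathbb C^2$. It is the contraction of the self-dual form $d\alpha/\lambda=z_1^{\lambda-2}dz_1\wedge dz_2$ with the radial field. Hence $*d\alpha=\lambda\alpha$ on $\mathbb S^3$. In normal coordinates at $(1,0)$ dilated by $\lambda$, the form $\lambda\alpha$ converges to $e^{ix_3}(dx_1+i\,dx_2)$ on compact subsets of $\mathbb C^3$. The real part of the limit is dual to $\Pi$.

Using the rotations which fix $(1,0)$, every finite sum of plane waves is thus a limit of rescaled $\lambda$-eigenfields. A field of $\mathscr B$ is the Fourier transform of an $L^2$ density on the unit sphere [EPR, §2], so it is a limit of such sums on compact subsets of $\mathbb C^3$. Apply this to a field $X_p$ given by Theorem D. The condition in that theorem is open in each eigenspace. ∎

## 4. Elements of bifurcation theory

### 4.1. Products of shears

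Let $V_g(x,y)=(x,y+g(x))$, which differs from $H_{-g}$ by a rotation. A *shear* is a map $V_g$, with $g$ polynomial, conjugated by a rotation. Part (a) of the next lemma is a parametric form of Turaev's approximation theorem [Tu].

**Lemma 4.1.** *(a) Every smooth family $(G_p)_{p\in\mathbb I^J}$ in $\mathrm{Symp}$ is a $C^\infty$ limit of finite products of shears, with fixed directions and with coefficients smooth in $p$.*

*(b) The map $\mathrm{St}_h$ is a uniform limit on $\mathcal D_h$ of maps $\psi^{-1}G\psi$ with $G\in\mathcal P$.*

*Proof.* A polynomial on $\mathbb R^2$ is a linear combination of powers of linear forms, and the Hamiltonian flow of such a power consists of shears. By the Lie–Trotter formula, the flow of a time dependent polynomial Hamiltonian is therefore a limit of products of shears. The convergence holds with all derivatives, including those in parameters, near every compact set of real or complex orbit segments.

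(a) The maps $z\mapsto(G_p(tz)-G_p(0))/t+tG_p(0)$ join $DG_p(0)$ to $G_p$. As $\mathbb I^J$ is contractible, the identity can be joined to $DG_p(0)$ smoothly in $p$. So $G_p$ is the time-one map on $\mathbb D$ of a smooth Hamiltonian $H(p,t,z)$. Approximate $H$ by polynomials.

(b) Let $(X,Y)=\psi(x,y)$ and $I=(X^2+Y^2)/2$. The chart $\psi$ maps $\{|y|<4\}$ biholomorphically onto $\{|I-4|<4\}$. The map $\mathrm{St}_h$ is a product of flow maps of the Hamiltonians $y^2=(I-4)^2$ and $\cos x=X/\sqrt{2I}$, along orbits which stay in $|y|\le2$. Replace $I^{-1/2}$ by its Taylor polynomials at $4$. ∎

Let $\mathcal P_m$ be the set of products of affine symplectic maps and at most $m$ maps $H_q$ with $\deg q\le2$. It is invariant under conjugacy by all invertible real linear maps. Its closure is taken for locally uniform convergence. Degenerations like the following one are familiar for polynomial automorphisms; compare [Fu].

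**Lemma 4.2.** *If $d\ge2$ and $\deg g\le d$, then $H_g\in\overline{\mathcal P_{d-1}}$.*

*Proof.* The case $d=2$ is trivial. Assume the statement for $d$, and let $D=d+1$. The inverse series $\beta(u)=u+u^2+2u^3+\cdots$ of $x-x^2$ has a positive coefficient $c$ in degree $D$. Let $g$ have degree $D$ and leading coefficient $c$.

Let $A$ be the Taylor polynomial of degree $d$ of $\beta(u)-\epsilon^Dg(\beta(u)/\epsilon)$. This function is bounded near $0$ as $\epsilon\to0$. Its coefficients in degrees $1$ and $D$ are $1+O(\epsilon)$ and $O(\epsilon)$. The map
$$F(x,y)=\big(x-A(y+x-x^2),\ y+x-x^2\big)$$
is a product of shears of degrees $2$ and at most $d$, so it lies in $\overline{\mathcal P_d}$. By the choice of $A$,
$$F(\epsilon X,\epsilon^DY)=\big(\epsilon^D(g(X)-Y+O(\epsilon)),\ \epsilon(X+O(\epsilon))\big).$$
The linear rescalings of the source and of the target have the same determinant, so $H_g\in\overline{\mathcal P_d}$. Conjugacy by $\operatorname{diag}(1,t)$ and passage to the limit give all leading coefficients. ∎

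### 4.2. What a critical family generates

**Theorem 4.3** (Moser [Mo]; uniform version, Fontich and Simó [FS]). *Near a saddle, a holomorphic area preserving map has the form $(x,y)\mapsto(\Lambda(xy)x,\ y/\Lambda(xy))$ in a real holomorphic symplectic chart, which depends holomorphically on parameters. Suppose that the maps are $\mathrm{id}+hV+O(h^2)$ on a fixed complex neighborhood of a saddle of a vector field $V$. Then the charts and their inverses are defined and bounded on neighborhoods independent of the small number $h$.*

**Proposition 4.4.** *A holomorphic $m$-parameter family which is critical at $0$, restricted to any real neighborhood of $0$, generates every element of $\mathcal P_m$.*

*Proof.* Take Moser charts for the period maps at one point of each $O_i$, with $\Lambda_i(0)=\lambda_i$. If $n$ periods take $(x_0,y_0)$ to $(x_1,y_1)$, then $I=x_0y_0$ solves $I=x_1y_0\Lambda_i(I)^{-n}$. Thus $I$ is exponentially small, and
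$$x_0=\lambda_i^{-n}x_1(1+o(1)),\qquad y_1=\lambda_i^{-n}y_0(1+o(1)).\tag{4.1}$$
The terms $o(1)$ are holomorphic in $(y_0,x_1,p)$ on a fixed domain. They are exponentially small, together with their derivatives.

The $j$-th tangency is described by an iterate $T_j=(T_j^1,T_j^2)$. At the parameter of tangency it sends a point $(x_j^*,0)$ of the chart at $O_2$ to a point $(0,y_j^*)$ of the chart at $O_1$. The function $T_j^1(\cdot,0)$ has a double zero at $x_j^*$, and $\mu_j$ is its critical value. At $(x_j^*,0)$ put
$$b_j=\tfrac12\partial_x^2T_j^1\ne0,\qquad\beta_j=\partial_xT_j^2=-1/\partial_yT_j^1 .$$

**Step 1: one more tangency.** The curve $C=\{\mu_1=\dots=\mu_{m-1}=0\}$ is parametrized by $\theta$. Choose $p_*\in C$ near $0$ with $\theta(p_*)$ irrational.

Both saddles have transverse homoclinic points. By (4.1), $W^u(O_2)$ contains graphs $y=\lambda_2^{-l}(y^\sharp+o(1))$ in the chart at $O_2$. Likewise $W^s(O_1)$ contains graphs $x=\lambda_1^{-k}(x^\sharp+o(1))$ in the chart at $O_1$. Here $x^\sharp,y^\sharp\neq0$. Near the first tangency, the splitting function of these two curves is
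$$\mu_m=\mu_1+\gamma_2\lambda_2^{-l}(1+o(1))-\gamma_1\lambda_1^{-k}(1+o(1)),$$
where $\gamma_1,\gamma_2$ are non-vanishing functions of $p$.

Take $l$ even. Since $\lambda_1<0$, we can fix the parity of $k$ so that $\gamma_2\lambda_2^{-l}$ and $\gamma_1\lambda_1^{-k}$ have the same sign. On $C$, the equation $\mu_m=0$ then becomes $\theta=l/k+O(1/k)$, with an error which is small in $C^1$. As $k\to\infty$ and $l/k\to\theta(p_*)$, it has a simple solution tending to $p_*$.

At this solution there are $m$ distinct orbits of quadratic tangency, with independent splitting functions. Moreover, given $\eta>0$, for large $k$ the group $\Gamma$ generated by $\lambda_1,\lambda_2$ approximates every non-zero real number with relative error less than $\eta$. We take this parameter as the new origin.

**Step 2: passages between tangencies.** Indices are now taken modulo $m$. Fix integers $k_j,l_j$ and let $n\to\infty$. The $j$-th passage consists of $n+k_j$ periods near $O_1$, a fixed transverse heteroclinic excursion, and $n+l_j$ periods near $O_2$.

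By transversality, the excursion can be solved for its initial $x$ and its final $y$, as in (4.1). We eliminate the intermediate coordinates by the contraction principle. The passage then takes $(x_0,y_0)$ near $(0,y_j^*)$ to $(x_1,y_1)$ near $(x_{j+1}^*,0)$ exactly when
$$x_0=A_j(y_0,x_1),\qquad y_1=B_j(y_0,x_1),$$
where $A_j,B_j$ are holomorphic and exponentially small. Area preservation and the chain rule give
$$\partial_{x_1}A_j=\partial_{y_0}B_j=c(p)\,\lambda_1(p)^{-n-k_j}\lambda_2(p)^{-n-l_j}(1+o(1)),\qquad c\ne0.\tag{4.2}$$

**Step 3: rescaling.** Put $t=(\lambda_1(0)\lambda_2(0))^{-n}$. For unknowns $\xi_j$, $z_j$ and $p$, define
$$\sigma_j(x)=B_{j-1}(z_{j-1},x),\qquad\Phi_j(x)=T_j^1(x,\sigma_j(x))-A_j\big(T_j^2(x,\sigma_j(x)),\xi_{j+1}\big).$$
Given real numbers $a_j,c_j$, consider the $3m$ equations
$$z_j=T_j^2(\xi_j,\sigma_j(\xi_j)),\qquad\Phi_j'(\xi_j)=tc_j,\qquad\Phi_j(\xi_j)=t^2a_j .$$
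For $A_j=B_j=t=0$ they have the solution $(x_j^*,y_j^*,0)$. It is non-degenerate, because $b_j\ne0$ and the $d\mu_j$ are independent. So for large $n$ there is a real solution exponentially close to it. In particular $\lambda_i(p)^n/\lambda_i(0)^n\to1$. Hence (4.2), divided by $t$, tends to $\rho_j=c(0)\lambda_1^{-k_j}\lambda_2^{-l_j}$.

Use the charts of constant Jacobian
$$\phi_j(X,Y)=\big(\xi_j+tX,\ \sigma_j(\xi_j+tX)+t^2Y\big).$$
The map $T_j$ followed by the $j$-th passage sends $\phi_j(X,Y)$ to $(x',y')=\phi_{j+1}(X',Y')$ exactly when $T_j^1=A_j(T_j^2,x')$ and $y'=B_j(T_j^2,x')$. Divide both equations by $t^2$. By Taylor's formula they converge, on bounded complex sets, to
$$a_j+c_jX+b_jX^2-Y/\beta_j=\rho_jX',\qquad Y'=\rho_j\beta_jX .$$
With $D_\kappa=\operatorname{diag}(1/\kappa,\kappa)$, the limit map is $D_{\kappa_j}H_{q_j}$, where $\kappa_j=\rho_j\beta_j$ and $q_j=\beta_j(a_j+c_jX+b_jX^2)$.

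The orbits considered accumulate only on the two saddles, the heteroclinic orbit and the $m$ tangency orbits. They approach $(x_1^*,0)$ once per cycle, which gives the disjointness required in Definition 3.4. So the family generates
$$D_{\kappa_m}H_{q_m}\cdots D_{\kappa_1}H_{q_1},\tag{4.3}$$
where each $q_j$ is any quadratic polynomial with leading coefficient $\beta_jb_j$, and each $\kappa_j$ is any element of a coset of $\Gamma$.

**Step 4: conclusion.** We have $H_q=D_{1/s}H_{\tilde q}D_{1/s}$ with $\tilde q(x)=q(x/s)/s$. This multiplies the leading coefficient by $s^{-3}$. So, up to a linear conjugacy and a change of the cosets, the leading coefficients in (4.3) can be any non-zero numbers. Letting $\eta\to0$, we obtain (4.3) for all $q_j$ and all $\kappa_j\ne0$.

Finally, an affine symplectic map with non-zero upper right entry has the form $V_rD_\kappa H_{r'}$ with $r,r'$ affine functions. Absorbing $r,r'$ into the quadratic factors, we see that a dense subset of $\mathcal P_m$ is affinely conjugate to maps (4.3). ∎

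### 4.3. Two critical families

Both families below are recurrences which reduce, at $\epsilon=0$, to algebraic equations that can be solved site by site. We use three standard consequences of the implicit function theorem in $\ell^\infty$; compare [AA].

- A solution at $\epsilon=0$ made of simple roots continues uniquely and holomorphically to small $\epsilon$ and to nearby values of the other parameters.
- The linearized recurrence along it has no non-zero bounded solution. So periodic sequences give saddles, and sequences which are periodic near each end give transverse heteroclinic orbits.
- If we prescribe the unknown at one site and drop the equation at that site, the two half-lines decouple. If both consist of simple roots and are eventually periodic, they parametrize pieces of an unstable and of a stable manifold. The dropped equation is the difference of these two graphs.

*Proof of Proposition 3.6(a).* The orbits of $F_{a,b}$ solve
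$$u_{n+1}-2u_n+u_{n-1}=s_n(a_n-u_n^2/2),$$
where $(s_n)=(+,+,-,-)$ and $(a_n)=(a,b,b,a)$ are $4$-periodic. Put $u_n=s_n(2+v_n)$, $a+2=2/\epsilon^4$ and $b+2=2c/\epsilon^2$. Put $v_n=-2w_n/\epsilon^2$ for $n\equiv1,4$, and $v_n=2w_n/\epsilon$ for $n\equiv2,3$. One period of the recurrence becomes
$$w_1^2=1-\epsilon^3w_2-\epsilon^2w_0,\qquad w_2^2=c+w_1+\epsilon w_3,$$
$$w_3^2=c+w_4+\epsilon w_2,\qquad w_4^2=1-\epsilon^3w_3-\epsilon^2w_5 .$$

We work near $(c,\epsilon)=(1,0)$, where $a>b$. The blocks $(1,\sqrt2,-\sqrt2,1)$ and $(1,\sqrt2,\sqrt2,1)$ give homoclinically related saddle fixed points $O_1$ and $O_2$. Place the block $(-1,0,\sqrt2,1)$ between a past of $O_2$ and a future of $O_1$, and drop its second equation. That equation reads $w_2^2=c-1+O(\epsilon)$. So there is a quadratic tangency along a curve $c=1+O(\epsilon)$, and it is unfolded by $c$.

At a fixed point the trace is $v_1v_2v_3v_4+O(\epsilon^{-4})=16\epsilon^{-6}(w_2w_3+O(\epsilon^2))$. Along the curve,
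$$w_2w_3=-(c+1)+O(\epsilon^2)\ \text{ at }O_1,\qquad w_2w_3=c+1+\sqrt2\,\epsilon+O(\epsilon^2)\ \text{ at }O_2 .$$
Hence $\lambda_1<-1$, and $\theta$ tends to $1$ as $\epsilon\to0$ without being equal to $1$. So $\theta$ has non-zero derivative at some point of the curve, and the family is critical there. ∎

**Lemma 4.5.** *For $d\ge2$, the set $\overline{\mathcal P_d}$ contains a holomorphic critical family with $d+1$ parameters.*

*Proof.* Define $g_0$ by $g_0(2\cos t)=2\cos dt$. It has $d-1$ simple critical points $c_j$, with $g_0(c_j)=\pm2$. Also $g_0(2)=2$ and $g_0'(2)=d^2$. At its zeros, $0<|g_0'|\le d/\sin\frac\pi{2d}<d^2$.

The parameters are $g=g_0+r$ with $\deg r\le d-2$, a number $\kappa$ near $1$, and a small $\epsilon<0$. With $s(y)=(y^2-1)/(2\epsilon)$, the map $H_sD_\kappa H_g$ lies in $\overline{\mathcal P_d}$ by Lemma 4.2. It sends $(x_n,y_{n-1})$ to $(x_{n+1},y_n)$, where
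$$g(x_n)=y_{n-1}+\kappa y_n,\qquad y_n^2=1+2\epsilon(\kappa x_n+x_{n+1}).$$
At $(g,\kappa,\epsilon)=(g_0,1,0)$ the $y_n$ are signs. At a change of sign, $x_n$ can be any zero of $g_0$.

Fix two consecutive zeros $z,\tilde z$. Let $O_1$ be the saddle given by $x_n=2$, $y_n=1$. Let $O_2$ be the saddle given by $x_n=z$, $y_n=(-1)^n$. They are homoclinically related, with $\lambda_1\sim d^2/\epsilon<-1$ and $|\lambda_2|\sim g_0'(z)^2/\epsilon^2$.

For $1\le j\le d-1$, choose a sequence with $x_0=c_j$ and $(x_{-1},x_1)=(z,\tilde z)$. Complete it by simple roots, coming from $O_2$ and going to $O_1$. Choose a $d$-th sequence in the same way, with $x_0=c_1$ and $(x_{-1},x_1)=(\tilde z,z)$. With $\sigma=g_0(x_0)/2$, the dropped equation at site $0$ is
$$g(x)-\sigma(1+\kappa)-\epsilon\sigma\big[(1+\kappa^2)x+\kappa(z_-+z_+)\big]+O(\epsilon^2)=0,$$
where $z_\pm$ is the root of $g=\pm\sigma(1-\kappa)$ near $x_{\pm1}$.

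Let $\mu_1,\dots,\mu_d$ be the critical values of the left sides. The derivative of $(\mu_1,\dots,\mu_{d-1})$ with respect to $r$ is $r\mapsto(r(c_j))_j$, which is invertible. Furthermore
$$\frac{\mu_1-\mu_d}\epsilon=2(\kappa-1)\Big(\frac1{g_0'(\tilde z)}-\frac1{g_0'(z)}+O(|r|+|\kappa-1|)\Big)+O(\epsilon),$$
and $g_0'(z)$, $g_0'(\tilde z)$ have opposite signs. By the implicit function theorem, $\mu_1=\dots=\mu_d=0$ is a curve parametrized by $\epsilon$. For $\epsilon\neq0$ it carries $d$ distinct quadratic tangencies with independent splitting functions.

Along this curve $\theta\to1/2$ as $\epsilon\to0$. But $\theta\ne1/2$, because $|g_0'(z)|<d^2$. So the family is critical at some point of the curve. ∎

*Proof of Proposition 3.6(b).* By Proposition 4.4 the family generates $\mathcal P_2$. If it generates $\mathcal P_d$, then it generates the family of Lemma 4.5, and so $\mathcal P_{d+1}$ by Proposition 4.4 and transitivity. By Lemma 4.2, every element of $\mathcal P$ lies in some $\overline{\mathcal P_m}$. ∎

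## 5. Proof of Propositions 3.2 and 3.3

### 5.1. Plane waves at infinity

*Proof of Proposition 3.2.* In polar coordinates $(r,\omega)$, the function $v=rX$ satisfies $v_{rr}+v+r^{-2}\Delta_\omega v=0$. This gives the Rellich identity
$$\frac d{dr}\int_{\mathbb S^2}\big(|v_r|^2+|v|^2-r^{-2}|\nabla_\omega v|^2\big)\,d\omega=2r^{-3}\int_{\mathbb S^2}|\nabla_\omega v|^2\,d\omega .$$
The integral on the left is bounded, by sharp decay. Writing $\nabla^\perp$ for the derivative orthogonal to $x$, we get
$$\int_{|x|>1}\big(|x|\,|\nabla^\perp X|\big)^2\,\frac{dx}{|x|^3}<\infty .$$
The measure $|x|^{-3}dx$ has infinite mass at infinity. Averaging over the centers, we find $z_n$ with $|z_n|\ge n^2$ and $\int_{B(z_n,n)}|x|^2|\nabla^\perp X|^2\,dx\le1/n$.

Along a subsequence and after a rotation, $z_n/|z_n|\to(0,0,1)$ and $|z_n|X(z_n+\cdot)$ converges in $C^\infty_{loc}$. The limit is a Beltrami field which depends only on $x_3$. Solving the resulting ordinary differential equation, it equals $a\Pi$ after a rotation about the vertical axis. ∎

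### 5.2. Modulated plane waves and light rays

For a function $n$ on $\mathbb R^2$, consider the divergence-free field $\xi_n$ on $\mathbb R^2\times\mathbb R$ given by
$$\dot q=n(q)(\cos\vartheta,\sin\vartheta),\qquad\dot\vartheta=\partial_2n\cos\vartheta-\partial_1n\sin\vartheta .$$
For $n>0$ it describes light rays in a medium of refractive index $n$. Note that the angle $\vartheta$ is real, and not taken modulo $2\pi$. We write $u(q)=\int\hat u(\zeta)e^{i\zeta\cdot q}d\zeta$ and $|u|_1=\|\hat u\|_{L^1}$. This norm is invariant under linear changes of the variable $q$.

**Lemma 5.1.** *For $\delta>0$ there is a continuous linear map $Y_\delta:C_c^\infty(\mathbb R^2)\to\mathscr B$ with $\sup|Y_\delta[u]|\le2|u|_1$ and the following property. In the coordinates $(q,\vartheta)=(\delta x_1,\delta x_2,-x_3)$, the field $\delta^{-1}(a\Pi+Y_\delta[u])$ converges to $\xi_{a+u}$ in $C^\infty_{loc}$ as $\delta\to0$, also with parameters.*

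*Proof.* For $\eta\in\mathbb R^2$ with $|\eta|<1$, put $k(\eta)=(\eta,-\sqrt{1-|\eta|^2})$. Project $(1,-i,0)$ orthogonally on the line $\{e\in\mathbb C^3:ik(\eta)\times e=e\}$. Multiply by a cutoff with values in $[0,1]$, equal to $1$ near $0$ and supported in $|\eta|<1/2$. Call the result $e(\eta)$.

Then $|e|\le\sqrt2$ and $e(0)=(1,-i,0)$. Since $k\cdot e=0$, we have $e_3(\eta)=\eta_1-i\eta_2+O(|\eta|^2)$. Define
$$Y_\delta[u](x)=\operatorname{Re}\int\hat u(\zeta)\,e(\delta\zeta)\,e^{ik(\delta\zeta)\cdot x}\,d\zeta .$$
This is a Beltrami field satisfying the stated bound. It is the Fourier transform of a smooth density on the sphere, so it lies in $\mathscr B$ by stationary phase.

The phase equals $\zeta\cdot q+\vartheta\sqrt{1-\delta^2|\zeta|^2}$. By dominated convergence, the horizontal part of $Y_\delta[u]$ tends to $u(\cos\vartheta,\sin\vartheta)$. The vertical part, divided by $\delta$, tends to $\partial_1u\sin\vartheta-\partial_2u\cos\vartheta$. The same holds for all derivatives. Finally $\Pi=(\cos\vartheta,\sin\vartheta,0)$. ∎

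### 5.3. A closed ray through a system of lenses

**Lemma 5.2.** *Given $\epsilon$ and $\mathcal O$ as in Proposition 3.3, there is a smooth family $(u_p)$ in $C_c^\infty(\mathbb R^2)$ with $|u_p|_1<\epsilon$ such that the fields $\xi_{1+u_p}$ have return maps in $\mathcal O$, on an analytic disk section.*

*Proof.* **Step 1: the closed ray.** Let $\gamma$ be a smooth figure eight in the plane, straight near its double point. Let it contain the positively oriented segment $[-1,2]\times\{0\}$, away from that point. Its total curvature is zero, so its lift by the tangent angle is a closed embedded curve in $\mathbb R^2\times\mathbb R$.

Let $s$ be the arc length, $k(s)$ the signed curvature and $\rho$ the normal coordinate. Take $\chi\in C_c^\infty(\mathbb R)$ with $\chi(0)=0$ and $\chi'(0)=1$. For small $w>0$ put $u^0=w\,k(s)\chi(\rho/w)$. This is well defined because $k$ vanishes near the double point.

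Along $\gamma$ we have $u^0=0$ and $\partial_\rho u^0=k$. So the lift of $\gamma$ is a periodic orbit of $\xi_{1+u^0}$. By the Cauchy–Schwarz inequality,
$$|u^0|_1\le C\|u^0\|_{L^2}^{1/2}\|D^2u^0\|_{L^2}^{1/2}\le Cw^{3/4}w^{-1/4}.$$
Fix $w$ so that $|u^0|_1<\epsilon/2$.

**Step 2: the lenses.** Let $U_p\in C_c^\infty((0,1)\times\mathbb R)$ be a smooth family, and put
$$u_p=u^0+\sigma^2U_p(q_1,q_2/\sigma).$$
The added term has norm $\sigma^2|U_p|_1$, which tends to $0$ with $\sigma$.

Along the straight segment, take $q_1$ as time, and put $q_2=\sigma Q$, $n\sin\vartheta=\sigma P$, with $n=1+u_p$. On $\{q_1=0\}$ the flux form is a constant times $dQ\wedge dP$. The ray equations become
$$Q'=P+O(\sigma^2),\qquad P'=\partial_QU_p(q_1,Q)+O(\sigma^2).$$
So the map from $q_1=0$ to $q_1=1$ converges to the time-one map $M_{U_p}$ of $Q''=\partial_QU_p$.

The map along the rest of the loop does not depend on $\sigma$ before rescaling. After rescaling it converges to its differential $A\in SL_2(\mathbb R)$. Hence the first return map to a fixed disk of the $(Q,P)$ plane converges to $A\circ M_{U_p}$, with all derivatives in $(Q,P,p)$.

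**Step 3: the families $(M_{U_p})$ are dense.** Concentrating $U_p$ near finitely many times, we approximate any product of kicks $V_g$ and free flights $E_\tau(Q,P)=(Q+\tau P,P)$ whose flight times $\tau>0$ add up to $1$.

The product $R_\tau=V_{-Q/\tau}E_\tau V_{-Q/\tau}$ is the map $(Q,P)\mapsto(\tau P,-Q/\tau)$, which has order four. So the products $R_\tau V_gR_\tau^3$ give all horizontal shears, in an arbitrarily prescribed time $4\tau$. Vertical and horizontal shears generate the rotations. By Lemma 4.1(a), we can therefore choose $(U_p)$ so that $(A\circ M_{U_p}|_{\mathbb D})$ lies in $\mathcal O$. Then take $\sigma$ small. ∎

*Proof of Proposition 3.3.* Take $u_p$ from Lemma 5.2 with $(a+1)|u_p|_1<\epsilon/4$. Let $\chi_0\in C_c^\infty(\mathbb R^2)$ equal $1$ on a disk containing the projections of the orbits used. Take $0<b<1$ with $b|\chi_0|_1<\epsilon/4$, and put $v_p=b\chi_0+(a+b)u_p$.

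Over that disk, $\xi_{a+v_p}=(a+b)\xi_{1+u_p}$. By Lemmas 5.1 and 3.1, the fields $Y_p=Y_\delta[v_p]$ have the required properties for small $\delta$. They are analytic, so the coordinates given by Lemma 3.1 on the section are analytic too. ∎

## 6. Proof of Proposition 3.8

Let $f$ be an $h$-standard return map of $X$. All estimates below hold for small $h$, uniformly in $f$. Put $\varrho=e^{-\pi^2/h}$.

### 6.1. The separatrix map

In the coordinates $(x,y/h)$ we have $f=\mathrm{id}+hV+O(h^2)$ on bounded complex sets, where $V$ is the field of the pendulum $\ddot x=\sin x$. The map $f$ has a saddle with $x_*=O(h^{18})$ and multiplier $e^{\lambda_0}$, where $\lambda_0=h+O(h^3)$.

By Theorem 4.3 there is a chart $\Phi$, of uniform size and constant Jacobian, in which
$$f(u,v)=(e^{\lambda(I)}u,\ e^{-\lambda(I)}v),\qquad I=uv,\quad\lambda(I)=\lambda_0(1+O(I)).$$
Scale $u$ and $v$ so that $x=x_*+4u-4v+\cdots$. Then the positive half-axes correspond to the upper separatrix loop of the pendulum, $x=4\arctan e^T$. Put $E=\int_0^I\lambda/\lambda_0$ and
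$$\Phi_u(t,E)=\Phi(e^{\lambda t},Ie^{-\lambda t}),\qquad\Phi_s(t,E)=\Phi(Ie^{\lambda t},e^{-\lambda t}).$$
These charts have the same constant Jacobian, and both conjugate $t\mapsto t+1$ to $f$. We extend them along the loop by this property. Near the saddle,
$$\Phi_s(t,E)=\Phi_u(t+\lambda^{-1}\log I,\ E).\tag{6.1}$$

The separatrix is holomorphic and embedded for $|\operatorname{Im}T|<\pi/2$. Over $O(1/h)$ steps, the iterates of $f$ converge to the pendulum flow. So, as functions of $(T,E)=(ht,E)$, both charts are uniformly bounded embeddings for $|\operatorname{Re}T|\le6$, $|\operatorname{Im}T|\le0.95\pi/2$ and $|E|$ less than a small constant. On $E=0$ they converge to the separatrix. Therefore
$$\Phi_s^{-1}\Phi_u(t,E)=(t+A(t,E),\ E+B(t,E))$$
is defined for $|\operatorname{Re}ht|\le5$, $|\operatorname{Im}ht|\le0.9\pi/2$ and $|E|\le r$, with $r$ uniform. The functions $hA$ and $B$ are bounded, and $1$-periodic in $t$. Their Fourier coefficients thus satisfy
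$$h|A_j(E)|+|B_j(E)|\le C\varrho^{0.9|j|}.\tag{6.2}$$

By area preservation, $\int_0^1B(1+\partial_tA)\,dt$ does not depend on $E$. At $E=0$ it is proportional to the signed area between the two invariant manifolds over a fundamental domain. That area is the flux of $f$, which is zero. Hence
$$B_0(E)=O(\varrho^{1.8}/h).\tag{6.3}$$
Let $\beta=B_1(0)$. The key estimate, proved in §6.3, says that this harmonic dominates.

**Lemma 6.1.** *For small $h$, we have $|\beta|\ge\varrho^{1.5}$.*

The quotient of the flow box $\Phi_u$ by $t\mapsto t+1$ is itself an annular section of $X$. Indeed, reparametrize time so that the return time of $f$ is $1$, and take the surface swept by the time $-t$ images of the points $\Phi_u(t,E)$.

An orbit with small $E+B>0$ follows the loop once, passes the saddle and comes back to this section. By (6.1), the return map is
$$E'=E+B,\qquad t'=t+A+\lambda(I')^{-1}\log I'\pmod1,$$
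where $I'$ corresponds to $E'$. Put $\mathcal E=E/(2|\beta|)$, $x=2\pi t+\arg\beta+\pi/2$ and $\nu=2\pi/\lambda_0$. Consider the complex domain
$$|\operatorname{Im}x|\le h^{-1/2},\qquad|\mathcal E|\le h^{-4},\qquad\operatorname{Re}(\mathcal E+\sin x)\ge1 .$$
There (6.2), (6.3) and the Cauchy estimates in $E$ give $B=2|\beta|\sin x+O(\varrho^{1.7})$ and $A=A_0(0)+O(\varrho^{0.8})$. By Lemma 6.1, the return map becomes
$$\mathcal E'=\mathcal E+\sin x+O(\varrho^{0.1}),\qquad x'=x+\nu\log\mathcal E'+\varpi+O(\varrho^{0.1}),\tag{6.4}$$
for some real constant $\varpi$.

### 6.2. Two rescalings of the separatrix map

*Proof of Proposition 3.8.* **Step 1: the class reproduces itself.** The solutions of $\nu\log\mathcal E_0+\varpi\in2\pi\mathbb Z$ form a geometric progression of ratio $e^{\lambda_0}$, which is close to $1$. Choose one for which $h'=(\nu/\mathcal E_0)^{1/2}$ lies in $[h/4,h/2]$. In the variable $y=h'^2(\mathcal E-\mathcal E_0)$, the map (6.4) reads, on $\mathcal D_{h'}$,
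$$y'=y+h'^2\sin x+O(\varrho^{0.1}),\qquad x'=x+\nu\log(1+y'/\nu)+O(\varrho^{0.1}).$$
For $|y|\le3$, the function $\omega(y)=\nu\log(1+y/\nu)$ satisfies $|\omega'(y)-1|\le|y|/(\nu-3)\le h'|y|$. So this return map is $h'$-standard, provided that $h$ is less than some absolute constant $h_0$.

By induction, $X$ has $h$-standard return maps with $h\to0$. Hence it has return maps (6.4) with $\nu\to\infty$ and errors exponentially small in $\nu$.

**Step 2: these maps generate $F_{a,b}$.** Fix $a>b$. Choose odd multiples $K$ of $\pi$ with $K^3/\nu\to a-b$. Put $\mathcal E_j=\mathcal E_0e^{jK/\nu}$, where now $\nu\log\mathcal E_0+\varpi\equiv\pi\pmod{2\pi}$. The admissible values of $\mathcal E_0$ have relative spacing $O(K^{-3})$, so we can arrange that
$$\mathcal E_1-\mathcal E_0=1-\frac{a+o(1)}{K^2}.$$
Multiplying by $e^{K/\nu}$, we get
$$\mathcal E_2-\mathcal E_1=1-\frac{b+o(1)}{K^2}.$$
Also $\nu/\mathcal E_j=K(1+o(1))$. For $j=0,1,2$, the phases $\nu\log\mathcal E_j+\varpi$ are $\pi,0,\pi$ modulo $2\pi$.

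Consider the cycle of four distinct points
$$(\tfrac\pi2,\mathcal E_0),\quad(\tfrac\pi2,\mathcal E_1),\quad(-\tfrac\pi2,\mathcal E_2),\quad(-\tfrac\pi2,\mathcal E_1).$$
At each of them use the chart $x=\pm\frac\pi2+u/K$, $\mathcal E=\mathcal E_j+e/K^2$. By Taylor's formula, the four transitions under (6.4) converge on bounded complex sets to $S_a^+$, $S_b^+$, $S_b^-$ and $S_a^-$, in this order. The four boxes are disjoint, so $F_{a,b}$ is generated. ∎

### 6.3. Lower bound on the splitting

Write $\delta^2u(t)=u(t+1)-2u(t)+u(t-1)$. For two functions $u,\tilde u$ put
$$W[u,\tilde u](t)=u'(t)\,(\tilde u-u)(t+1)-u'(t+1)\,(\tilde u-u)(t).$$
We use the following fact about the semistandard map. The limit in it is Lazutkin's constant.

**Theorem 6.2** (Lazutkin; see Gelfreich [Ge], and Suris [Su] for the non-vanishing). *The equation $\delta^2u=e^u$ has holomorphic solutions $u_-,u_+$ on $\{\operatorname{Im}\tau<0\}$ such that $u_\mp=\log(2/\tau^2)+O(\tau^{-2})$ as $\operatorname{Re}\tau\to\mp\infty$ along horizontal lines, for the same branch of the logarithm. As $\ell\to+\infty$, the quantity $e^{2\pi\ell}\,|W[u_-,u_+](-i\ell)|$ has a positive limit.*

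*Proof of Lemma 6.1.* Let $x_u(t)$ and $x_s(t)$ be the first coordinates of $\Phi_u(t,0)$ and $\Phi_s(t,0)$. Put
$$x_0=4\arctan e^{ht},\qquad v=x_0'=\frac{2h}{\cosh ht},\qquad s=h+|v|,$$
$$\tau=t-\frac{i\pi}{2h},\qquad\ell=-\operatorname{Im}\tau .$$
For a large constant $L$, let
$$\mathcal R=\big\{|\operatorname{Re}t|\le4/h,\ \ \operatorname{Im}t\ge0,\ \ \ell\ge\max(L,|\operatorname{Re}t|^{5/6})\big\}.$$

**Step 1: continuation towards the singularity.** Write $x_u=x_0+v\zeta$. We claim that $x_u$ extends holomorphically to the $3$-neighborhood of $\mathcal R$, with
$$|\zeta|\le C\big(h\log(1/h)+|\tau|^3\ell^{-4}\big).\tag{6.5}$$
We also claim that it extends to $-4/h\le\operatorname{Re}t\le0$, $L\le\ell\le\pi/(2h)$, with
$$|\zeta|\le C\big(h\log(1/h)+1/|\tau|\big).\tag{6.6}$$

We iterate $f$ along horizontal lines, starting where $|e^{ht}|\approx h^5$. There the chart $\Phi$ gives $x_u=x_*+4e^{\lambda_0t}(1+O(h^5))$. So at the start $\zeta=O(h\log(1/h))$ and $\zeta(t)-\zeta(t-1)=O(h^2)$.

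We have $x_0''=h^2\sin x_0$ and $|x_0^{(k)}|\le C_k|v|s^{k-1}$. Since $e^{ix_0}=\tanh^2(h\tau/2)$, we also have $h^2e^{|\operatorname{Im}x_0|}\le Cs^2$. Suppose that $|\zeta|\le1$ at $t-1$ and at $t$. Then $|y|\le C|v|$, the orbit is in $\mathcal D_h$ for $L$ large, and Definition 3.7 gives
$$\delta^2x_u=h^2\sin x_u+O(h|v|^2s+h^{20}).$$
Expanding around $x_0$, and using $\delta^2x_0=x_0''+O(|v|s^3)$ and $\delta^2v=x_0'''+O(|v|s^4)$, we obtain
$$\delta^2(v\zeta)-(\delta^2v)\zeta=O(|v|s^3).$$
Put $J(t)=v(t)v(t-1)(\zeta(t)-\zeta(t-1))$. The left side, multiplied by $v(t)$, equals $J(t+1)-J(t)$. Thus
$$J(t+1)-J(t)=O(|v|^2s^3).$$

For $\operatorname{Re}ht\le-1$ we have $|v|\asymp h|e^{ht}|$ and $s\asymp h$. For $|\operatorname{Re}ht|\le5$ we have $|v|\asymp s\asymp1/|\tau|$. Summing, we find $J=O(|v|^2s^2)$ for $\operatorname{Re}t\le0$, and $J=O(\ell^{-4})$ for $\operatorname{Re}t\ge0$. So the increments of $\zeta$ are $O(s^2)$ and $O(|\tau|^2\ell^{-4})$ respectively. A second summation gives (6.6) and (6.5).

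Near $\mathcal R$ we have $|\tau|^3\ell^{-4}\le C\ell^{-2/5}$. So for $L$ large and $h$ small the bound $|\zeta|\le1$ propagates, and the claims follow. Iterating $f^{-1}$ gives the same estimates for $x_s$, with $\operatorname{Re}t$ replaced by $-\operatorname{Re}t$.

**Step 2: a small splitting stays small near the singularity.** Suppose that $|\beta|<\varrho^{1.5}$ along a sequence $h\to0$. Put $\alpha=A_0(0)$. It is real, and it tends to $0$ by (6.2), (6.3) and (6.5) on the real axis. Let $W=W[x_u,\,x_s(\cdot+\alpha)]$. By Step 1 and the Cauchy estimates, $W$ is uniformly bounded on $\mathcal R$.

For real $t$ we have $\Phi_u(t,0)=\Phi_s(t+A,B)$, with $B=O(\varrho^{1.5})$ and $A-\alpha=O(\varrho^{0.9}/h)$. Hence
$$x_s(t+\alpha)-x_u(t)=-(A(t,0)-\alpha)\,x_u'(t)+O(\varrho^{1.5}).$$
Since $A$ is $1$-periodic, the first term cancels in $W$. Thus $|W|\le\varrho^{1.4}$ on the real side of $\mathcal R$.

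Put $c=2.8\pi$ and consider the harmonic function
$$\mathcal H=-c\ell+C_1\operatorname{Re}\big((i\tau)^{5/6}\big)+C_2+\frac{c\pi}{2h}\,\frac{\sin(h\ell)\cosh(h\operatorname{Re}t)}{\cosh4}.$$
Its last three terms are non-negative on $\mathcal R$. For large constants $C_1,C_2$ it dominates $\log|W|$ on the boundary:

- On the real side, $-c\ell=\log\varrho^{1.4}$.
- On the vertical sides, the last term is at least $c\ell$.
- On the upper boundary, $\ell\le L+|\tau|^{5/6}$, while $\operatorname{Re}((i\tau)^{5/6})\ge\cos(5\pi/12)|\tau|^{5/6}$.

On $\operatorname{Re}t=0$, the last term is less than $0.06\,c\ell$. So the maximum principle gives, on that line,
$$\log|W|\le-2.6\pi\ell+C_1\ell^{5/6}+C_2,\tag{6.7}$$
with constants independent of $h$.

**Step 3: the limit.** Regard $\log(h^2/2)-ix_u$ and $\log(h^2/2)-ix_s$ as functions of $\tau$. By Step 1 and Montel's theorem, they converge along a subsequence. By Definition 3.7 the limits solve $\delta^2u=e^u$. By (6.6) they equal $\log(2/\tau^2)+O(\tau^{-2})$ as $\operatorname{Re}\tau\to-\infty$ and $+\infty$ respectively.

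These properties identify the limits with $u_-$ and $u_+$. Indeed, the difference $z$ of two solutions with the same asymptotics at $-\infty$ is $O(\tau^{-2})$, and it solves $\delta^2z=(2\tau^{-2}+O(\tau^{-4}))z$. Apply the two summations of Step 1 with $v=1/\tau$ and $\zeta=\tau z$. They give $|\zeta(\tau)|\le C|\tau|^{-2}\sup_{n\ge0}|\zeta(\tau-n)|$ far to the left. So $z$ vanishes there, and hence everywhere by the recurrence. The case of $+\infty$ is symmetric.

Since $\alpha\to0$, the estimate (6.7) passes to the limit and holds for $W[u_-,u_+](-i\ell)$, for all $\ell\ge L$. As $2.6\pi>2\pi$, this contradicts Theorem 6.2. ∎
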